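\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\der}{\partial}
\newcommand{\Cf}{\mathfrak{C}}
\newcommand{\Ub}{\mathbb{U}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Sol}{\mathbb{S}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\res}{{\upharpoonright}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\tint}{int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\begin{document}

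\title{Type-Definable Groups and Thorn-Forking in Simple Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a type-definable group in a simple first-order theory need not be an intersection of definable groups, and in fact that a definable group $G$ in such a theory can have $G^{00}\neq G^0$. We also show that forking and thorn-forking can differ in a simple theory. Both examples come from a single construction, which presents suitable metric vector spaces as quotients of discrete simple structures by type-definable subspaces.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent Simple theories, introduced in \cite{Shelah} and developed in \cite{KP}, share most of the calculus of forking with stable theories. What they lack is definability of types, and so objects which are definable in the stable case are often only known to be type-definable in the simple case. This paper is about two long-standing questions of this kind.

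The first concerns groups. Hrushovski proved that every type-definable group in a stable theory is an intersection of definable groups \cite{HrUni}. The same holds in supersimple theories \cite{Wagner} and, over finite sets of parameters, in small theories \cite{Milliet}. Does it hold in every simple theory? The most basic instance involves connected components.

\begin{defn}
For a $\varnothing$-definable group $G$ and a small set $X$, the group $G^0_X$ is the intersection of the $X$-definable subgroups of finite index, and $G^{00}_X$ is the smallest subgroup of bounded index that is type-definable over $X$.
\end{defn}

The second question concerns Onshuus's thorn-forking \cite{Onshuus}, for which we use the equivalent definition due to Adler \cite{Adler}.

\begin{defn}\label{defn:thorn}
A tuple $a$ is \emph{thorn-independent} from $B$ over $C$ if for every small set of imaginaries $B'\supseteq BC$ there is an $a'\equiv_{BC}a$ such that $\acl^\eq(a'D)\cap\acl^\eq(B')=\acl^\eq(D)$ whenever $C\subseteq D\subseteq\acl^\eq(B')$.
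\end{defn}

Does thorn-independence coincide with forking independence in every simple theory? It does in theories with stable forking \cite{Onshuus} and in theories that eliminate hyperimaginaries \cite{Ealy}, even weakly \cite{BH}. Freitag and Mutchnik have recently refuted the stable forking conjecture \cite{FM}, but to our knowledge both of the questions above have remained open. Neither amounts merely to finding a hyperimaginary that cannot be eliminated. The first needs a group, and the second needs a hyperimaginary that is not even interbounded with imaginaries.

In continuous logic \cite{BBHU}, connected quotients of groups by type-definable subgroups are compatible with simplicity. An example is a pseudo-finite field with an additive character \cite{HrAx}. The difficulty lies in passing to discrete logic. If $\theta$ is a homomorphism onto the circle and we name the preimage of an arc, then translates of the new predicate give the strict order property (compare \cite[Sec.~2]{HrAx}). We will instead name sets that are allowed to be slightly wrong on a sparse collection of points. To control these errors we use the topometric spaces of Ben Yaacov \cite{BY}.

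\begin{defn}
A \emph{compact topometric space} is a compact Hausdorff space with a lower semi-continuous metric $\der$, which we allow to take the value $\infty$. We write $A^{<\e}$ and $A^{\leq\e}$ for the sets of points at distance $<\e$ and $\leq\e$ from some point of $A$. The metric is \emph{open} if $W^{<\e}$ is open whenever $W$ is open and $\e>0$. A closed set $Z$ is \emph{definable} if $Z^{<\e}$ is open for all $\e>0$.
\end{defn}

\begin{defn}\label{defn:suitable}
Let $k$ be a finite or countable field. A complete continuous theory $T$ in a countable language is \emph{suitable} if its models are $k$-vector spaces, possibly with extra structure, with a translation-invariant metric bounded by $1$, and
\begin{itemize}
\item the type of a tuple is determined by the $1$-types of its $k$-linear combinations,
\item for finite $\bar a$, each point of $S_1(\bar a)$ has a basis of definable neighborhoods, and
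\item $T$ is simple, i.e., the type of a finite tuple over any set does not divide over some countable subset.
\end{itemize}
\end{defn}

For each suitable $T$ we will construct a discrete simple theory $T^\flat$ of $k$-vector spaces with extra structure, in which the quotient of the monster model by a type-definable subspace is a saturated model of $T$. Applying this to a solenoid answers the first question negatively, and applying it to an atomless probability algebra answers the second negatively (Theorems~\ref{thm:groups} and \ref{thm:thorn}). Our type-definable groups are subgroups of definable groups, so we do not decide whether every type-definable group in a simple theory is at least contained in a definable one.

\begin{nota}
We write $\overline{A}$ and $\tint A$ for topological closure and interior, and reserve $\cl$ for the closure operator of Section~\ref{sec:forests}. In a model of $T$, $\|t\|$ means $d(t,0)$.
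\end{nota}

The plan of the construction comes from Hanson's realization of topometric spaces as type spaces of stable theories \cite{Hanson}. He labels a generic $\Rb$-forest by points of the given space. Openness of the metric lets a labelled path follow any small movement of its starting point (his Parallel Paths lemma), which makes genericity first-order, while the absence of cycles keeps the theory tame. We replace paths by configurations of vectors, and Lemma~\ref{lem:parallel} is the counterpart of his lemma. The second condition in Definition~\ref{defn:suitable} is a case of his notion of a dictionaric theory, and Lemmas~\ref{lem:approx} and \ref{lem:sandwich} adapt techniques developed for such theories in \cite{CatCon}. We also borrow amalgamation over closed substructures from Hrushovski \cite{HrSM}, the idea of enforcing sparseness by an orientation rather than a predimension from Evans \cite{Evans}, and the treatment of generic predicates from Chatzidakis and Pillay \cite{CP}.

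\section{Linear Forests}\label{sec:forests}

\noindent Fix $k$, and fix a sequence $(c_i)_{i<\omega}$ of non-zero scalars in which every non-zero scalar occurs infinitely often.

\begin{defn}
A \emph{fan} in a $k$-vector space $V$ is an injective function $p$ from a non-empty subset of $\omega$ to $V$. We say that $p(i)$ \emph{lies on} $p$ with \emph{code} $i$. The \emph{weight} of a finite formal combination $\sum m_ip(i)$ is $\sum m_ic_i$. A fan is \emph{outside} a subspace if its range is disjoint from that subspace.

A \emph{fanned space} is a vector space together with a set of fans with pairwise disjoint ranges. We regard it as a structure in the language $\Lc_0$ of $k$-vector spaces with binary relations $S_{ij}$, where $S_{ij}(v,w)$ says that $v=p(i)$ and $w=p(j)$ for one of the fans $p$. Thus the fans of a subspace are the non-empty restrictions of the fans of $V$.
\end{defn}

\begin{defn}
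Let $A$ be a subspace of a fanned space $V$ and let $F$ be a finite set of fans. We call $p\in F$ a \emph{leaf of $F$ over $A$} if there is a linear map $\lambda:V\to k$ which vanishes on $A$ and on the other fans in $F$ and has $\lambda(p(i))=c_i$ for all $i\in\dom p$.

We call $V$ a \emph{forest} if every finite non-empty set of fans has a leaf over $0$. We say that $A$ is \emph{closed} in $V$, written $A\leq V$, if every fan is contained in $A$ or is outside $A$, and every finite non-empty set of fans outside $A$ has a leaf over $A$. An embedding is \emph{closed} if its image is closed.
\end{defn}

By linear algebra, $p$ fails to be a leaf of $F$ over $A$ exactly when some combination from $p$ of non-zero weight lies in the span of $A$ and the other fans in $F$. Note also that $V$ is a forest exactly when $0$ lies on no fan and $0\leq V$.

\begin{defn}
An \emph{anchor} is a quantifier-free $\Lc_0$-formula $\gamma(\bar y;\bar x)$ of one of two kinds. The first kind is $S_{ij}(x,y)$. In the second kind, $\bar y$ is divided into non-empty blocks $\bar y_1,\dots,\bar y_n$, and $\gamma$
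\begin{itemize}
\item prescribes a code for each variable in $\bar y$,
\item says that each block lies on a single fan and that these $n$ fans are distinct, and
\item for each $s\leq n$, equates $x_s$ with a linear combination of $\bar y$ in which the part coming from $\bar y_s$ has non-zero weight.
\end{itemize}
\end{defn}

For example, `$y$ has code $i$ and $y=x$' is an anchor of the second kind.

\begin{lem}\label{lem:anchors}
Let $A$ be a subspace of a fanned space $V$.
\begin{enumerate}
\item $A\leq V$ if and only if $A$ contains every solution of every anchor with parameters in $A$.
\item Suppose that $A\leq V$, that $\gamma$ is of the second kind, and that $\bar w\in V$. Then only finitely many tuples with no entry in $A$ satisfy $\gamma(\bar y;\bar w+\bar a)$ for some $\bar a\in A$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Closure under anchors of the first kind says that each fan is contained in $A$ or is outside $A$, so assume this. If a solution of an anchor of the second kind over $A$ is not contained in $A$, then its equations show that those of its fans which are outside $A$ have no leaf over $A$. Conversely, suppose that a finite non-empty set of fans outside $A$ has no leaf over $A$. Choose a linear relation witnessing this for each of the fans. The vectors of the fans that occur in these relations solve an anchor over $A$.

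(2) Such a tuple is determined by its $n$-tuple of fans. Given infinitely many, we can pass to an infinite sequence in which each of the $n$ coordinates is constant or injective. We can then pick two members whose fans in the non-constant coordinates are all distinct. Subtracting their equations cancels the blocks in the constant coordinates and shows that the remaining fans have no leaf over $A$. This contradicts $A\leq V$.
\end{proof}

By (1), the relation $\leq$ is transitive, $A\leq V$ implies $A\leq B$ for $A\subseteq B\subseteq V$, each member of a $\leq$-chain is closed in the union, and intersections and directed unions of closed subspaces are closed. We write $\cl(X)$ for the smallest closed subspace containing $X$. By (2) with $A=0$, each instance of an anchor has finitely many solutions in a forest. So in a forest $\cl(X)\subseteq\acl(X)$ and $|\cl(X)|\leq|X|+\aleph_0$.

\begin{lem}\label{lem:free}
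Let $A$ and $B$ be forests with a common closed subspace $C$. Give the vector space $A\oplus_CB$ the fans of $A$ and the fans of $B$. This \emph{free amalgam} is a forest in which $A$ and $B$ are closed.
\end{lem}
\begin{proof}
The fans not contained in $B$ are the fans of $A$ outside $C$, and these are outside $B$. A linear functional on $A$ that vanishes on $C$ extends to one that vanishes on $B$. Hence $B$ is closed, and likewise $A$. The amalgam is a forest by transitivity.
\end{proof}

\begin{lem}\label{lem:tower}
If $A\leq B$ and $\dim(B/A)=n<\omega$, then $B$ has at most $n$ fans outside $A$, and there is a chain $A=B_0\leq\dots\leq B_n=B$ with $\dim(B_{j+1}/B_j)=1$.
\end{lem}
\begin{proof}
Removing leaves one at a time shows that vectors on distinct fans outside $A$ are linearly independent over $A$, which gives the bound. Suppose that $n>0$. If there are fans outside $A$, let $\lambda$ witness a leaf of the set of all of them, and put $B_{n-1}=\ker\lambda$. Otherwise let $B_{n-1}$ be any hyperplane containing $A$. In both cases $A\leq B_{n-1}\leq B$, and we continue by induction.
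\end{proof}

\begin{defn}
Closed subspaces $A$ and $B$ of a forest are \emph{free} if $A+B$ is closed and each of its fans is contained in $A$ or in $B$. In that case $A+B$ is the free amalgam of $A$ and $B$ over $A\cap B$.

For a set $X$ and a closed subspace $B$, let $X^B$ be the closure of the union of $X$ and all fans of $\cl(X\cup B)$ that are outside $B$.
\end{defn}

\begin{lem}\label{lem:countable}
If $X$ is countable, then so is $X^B$. Moreover, if $A$ is closed and $X^B\subseteq A\subseteq\cl(X\cup B)$, then $A$ and $B$ are free.
\end{lem}
\begin{proof}
Let $W_0$ be the span of $X$. Given a countable subspace $W_n$, let $F_n$ be the set of fans outside $B$ that carry an entry of a solution of an anchor of the second kind over $B+W_n$. This includes every fan outside $B$ that meets $B+W_n$. If we delete from such a solution the blocks lying in $B$, along with their equations, we still have a solution of an anchor over $B+W_n$. So $F_n$ is countable by Lemma~\ref{lem:anchors}(2). Let $W_{n+1}$ be spanned by $W_n$ and the fans in $F_n$.

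The space $B+\bigcup_nW_n$ is closed under both kinds of anchors, so it is $\cl(X\cup B)$. Its fans outside $B$ are those in $\bigcup_nF_n$. Both assertions follow.
\end{proof}

\section{The Space of Fans}

\noindent From now on we fix a suitable theory $T$. Vectors will be labelled by elements of a model of $T$, and unary predicates will describe the labels approximately. In this section we decide which combinations of errors are permitted along a fan.

\begin{defn}
Fix a countable uniformly dense set $\Phi$ of continuous functions $S_1(T)\to\Rb$ and a unary predicate $R_\varphi$ for each $\varphi\in\Phi$. The \emph{literals} are $R_\varphi$ and $\neg R_\varphi$, and their \emph{errors} at $q\in S_1(T)$ are $\varphi(q)$ and $-\varphi(q)$, respectively.

A \emph{color} is a choice of one of the two literals for each $\varphi$. A color \emph{fits} $q$ if all of its literals have error at most $1$ at $q$. The \emph{default color} of $q$ contains $R_\varphi$ exactly when $\varphi(q)\leq0$.
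\end{defn}

Colors form a compact zero-dimensional space, and fitting is a closed relation. A color fits at most one type, since for $q\neq q'$ there is a $\varphi\in\Phi$ with $\varphi(q)>1$ and $\varphi(q')<-1$. All literals in the default color of $q$ have error at most $0$ at $q$.

\begin{defn}
For finite $I\subset\omega$, let $U_I=\{u\in k^I:\sum u_ic_i=0\}$. Let $X_I$ be the space of pairs $(\delta,q)$, where $q=\tp(\bar b)$ is the type in $T$ of an $I$-tuple and $\delta$ assigns to each $u\in U_I$ a color that fits $\tp(\sum u_ib_i)$. We give $X_I$ the product topology and let $Y_I$ be its projection to the first coordinate.

Write $\bar b+t\bar c$ for $(b_i+c_it)_{i\in I}$. Points in different fibers of $X_I\to Y_I$ have distance $\infty$, and within a fiber
\[
\der((\delta,q),(\delta,q'))=\inf\{\|t\|:\bar b\models q,\ \bar b+t\bar c\models q'\}.
\]
\end{defn}

Both $X_I$ and $Y_I$ are compact, and $Y_I$ is zero-dimensional.

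\begin{prop}\label{prop:space}
$X_I$ is a compact topometric space with an open metric. Furthermore:
\begin{enumerate}
\item The fiber containing $(\delta,\tp(\bar b))$ consists of the points $(\delta,\tp(\bar b+t\bar c))$, with $t$ ranging over a monster model of $T$. It is a point or is topometrically isomorphic to $S_1(\bar a)$ for a finite tuple $\bar a$.
\item For $I\subseteq J$, preimages of definable sets under the restriction map $X_J\to X_I$ are definable.
\item The projection to $Y_I$ of a definable set is open.
\end{enumerate}
\end{prop}
\begin{proof}
We begin with (1). Adding $t\bar c$ does not change $\sum u_ib_i$ for $u\in U_I$. Conversely, suppose that $(\delta,\tp(\bar b))$ and $(\delta,\tp(\bar b'))$ are in $X_I$. Then $\sum u_ib_i\equiv\sum u_ib'_i$ for each $u\in U_I$. Since $U_I$ is a subspace, suitability implies that the two $U_I$-indexed tuples have the same type, so we may assume that they are equal. Then $\bar b'-\bar b$ has the form $t\bar c$. If $I\neq\varnothing$, the fiber contains the type of a tuple $\bar a$ with some entry equal to $0$. Both $t$ and $\bar a$ can be recovered linearly from $\bar a+t\bar c$, so $\tp(t/\bar a)\mapsto(\delta,\tp(\bar a+t\bar c))$ is a homeomorphism onto the fiber. It is an isometry by translation invariance.

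The set of pairs at distance at most $\e$ is a continuous image of the compact set of all $(\delta,\tp(\bar b,t))$ with $(\delta,\tp(\bar b))\in X_I$ and $\|t\|\leq\e$, so it is closed. A basic open set is given by a clopen condition on $\delta$ and a condition $\psi(\bar x)<0$ on $q$. Its open $\e$-neighborhood is given by the same condition on $\delta$ together with $\inf_t\max\{\psi(\bar x+t\bar c),\|t\|-\e\}<0$. Hence the metric is open.

For (2), let $\pi$ be the restriction map. Both $\der(x,\pi^{-1}Z)$ and $\der(\pi x,Z)$ are the infimum of $\|t\|$ over those $t$ for which adding $t\bar c$ carries $\pi x$ into $Z$. So $(\pi^{-1}Z)^{<\e}=\pi^{-1}(Z^{<\e})$. For (3), the open set $Z^{<2}$ is the union of the fibers that meet $Z$, and $X_I\to Y_I$ is a quotient map.
\end{proof}

We will identify subsets of $X_I$ with their preimages in $X_J$. By compactness, if $F$ is closed, then each $F^{\leq\e}$ is closed, and every open set containing $F$ contains some $F^{\leq\e}$. By openness of the metric, a closed set $Z$ is definable as soon as $Z\subseteq\tint Z^{<\e}$ for all $\e>0$.

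\begin{lem}\label{lem:approx}
If $F\subseteq O\subseteq X_I$ with $F$ closed and $O$ open, and $\e>0$, then there is an open $W\supseteq F$ with $\overline W\subseteq O\cap W^{<\e}$.
\end{lem}
\begin{proof}
Fix $\delta\in Y_I$ and let $P$ be its fiber. By suitability and compactness there is a set $D$, definable in $P$, with $F\cap P\subseteq D\subseteq O$. The set $P\setminus(O\cap D^{<\e})$ is closed and disjoint from $D$, so it is disjoint from $\overline W$ for some open $W\supseteq D$ in $X_I$. Now
\[
(F\setminus W)\cup\big(\overline W\setminus(O\cap W^{<\e})\big)
\]
is compact and misses $P$. It therefore misses all fibers over some clopen neighborhood of $\delta$. Partition $Y_I$ into finitely many clopen sets, each contained in such a neighborhood, and use the corresponding $W$ over each piece.
\end{proof}

\begin{lem}\label{lem:sandwich}
Let $Q\subseteq X_I$ be closed and $O\subseteq X_I$ open, and suppose that $Q\cap O\subseteq\tint Q^{<\e}$ for all $\e>0$. Then for every closed $F\subseteq Q\cap O$ there is a definable $Z$ with $F\subseteq Z\subseteq Q\cap O$.
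\end{lem}
\begin{proof}
Choose an open $O_0\supseteq F$ and $r>0$ with $(\overline{O_0})^{\leq4r}\subseteq O$. Put $F_0=F$ and $r_n=2^{-n}r$. Suppose that we have an open $O_n\subseteq O$ and a closed $F_n\subseteq Q\cap O_n$. By Lemma~\ref{lem:approx} there is an open $W_n\supseteq F_n$ with
\[
\overline{W_n}\subseteq O_n\cap Q^{<r_n}\cap W_n^{<r_n}.
\]
Put $F_{n+1}=Q\cap(\overline{W_n})^{\leq r_n}$ and $O_{n+1}=W_n^{<2r_n}$. Then $F_n\subseteq F_{n+1}\subseteq O_{n+1}$ and $W_n\subseteq F_{n+1}^{<r_n}$. For $m>n$ we have $O_m\subseteq W_n^{<4r_n}$. In particular $O_m\subseteq O$, so the construction can continue.

Let $Z$ be the closure of $\bigcup_nF_n$. Then $F\subseteq Z\subseteq Q$, and for each $n$,
\[
Z\subseteq(\overline{W_n})^{\leq4r_n}\subseteq W_n^{<5r_n}\subseteq Z^{<6r_n}.
\]
The first inclusion for $n=0$ gives $Z\subseteq O$. Since each $W_n^{<5r_n}$ is open, $Z$ is definable.
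\end{proof}

\begin{defn}
A \emph{pattern} is a finite set $\Sigma$ of pairs $(i,\rho)$, with $i<\omega$ and $\rho$ a literal, which does not assign a literal and its negation to the same $i$. Let $I(\Sigma)$ be the set of codes $i$ that occur. For $\Sigma\neq\varnothing$, let $\eta_\Sigma=2^{-|\Sigma|-\max I(\Sigma)}$. For $\sigma=(i,\rho)$, let $e_\sigma(\delta,\tp(\bar b))$ be the error of $\rho$ at $\tp(b_i)$.
\end{defn}

\begin{prop}\label{prop:permitted}
There are definable sets $Z_\Sigma\subseteq X_{I(\Sigma)}$, with $Z_\varnothing=X_\varnothing$, such that
\begin{enumerate}
\item $Z_{\Sigma\setminus\{\sigma\}}\cap\{e_\sigma\leq\eta_\Sigma\}\subseteq Z_\Sigma\subseteq Z_{\Sigma\setminus\{\sigma\}}$ for each $\sigma\in\Sigma$, and
\item $Z_{\{\sigma\}}\subseteq\{e_\sigma<2^{-i}\}$ for $\sigma=(i,\rho)$.
\end{enumerate}
\end{prop}
\begin{proof}
We use recursion on $|\Sigma|$. Given $\Sigma\neq\varnothing$, work in $X_{I(\Sigma)}$ and put
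\[
Q=\bigcap_{\sigma\in\Sigma}Z_{\Sigma\setminus\{\sigma\}},\qquad O_\sigma=\{e_\sigma<2\eta_\Sigma\},\qquad O=\bigcup_{\sigma\in\Sigma}O_\sigma.
\]

\emph{Claim.} $Q\cap O_\sigma=Z_{\Sigma\setminus\{\sigma\}}\cap O_\sigma$.

\emph{Proof of claim.} Let $x$ be in the right-hand side and let $\tau\in\Sigma\setminus\{\sigma\}$. By (1) for $\Sigma\setminus\{\sigma\}$, we have $x\in Z_{\Sigma\setminus\{\sigma,\tau\}}$. Since $e_\sigma(x)<2\eta_\Sigma\leq\eta_{\Sigma\setminus\{\tau\}}$, (1) for $\Sigma\setminus\{\tau\}$ gives $x\in Z_{\Sigma\setminus\{\tau\}}$. \hfill$\square_{\text{claim}}$

Given $x\in Q\cap O_\sigma$ and a sufficiently small $\e>0$, there is an open $W\ni x$ with $W^{<\e}\subseteq O_\sigma$. By the claim, the open neighborhood $W\cap Z_{\Sigma\setminus\{\sigma\}}^{<\e}$ of $x$ is contained in $Q^{<\e}$. So Lemma~\ref{lem:sandwich} gives a definable $Z_\Sigma$ with
\[
Q\cap\bigcup_{\sigma\in\Sigma}\{e_\sigma\leq\eta_\Sigma\}\subseteq Z_\Sigma\subseteq Q\cap O.
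\]
Now (1) follows from the claim, and (2) follows from $Z_\Sigma\subseteq O$.
\end{proof}

Applying (1) repeatedly, first to pass from $\Sigma$ to $\Sigma\cap\Sigma'$ and then to pass to $\Sigma'$, gives the following.

\begin{cor}\label{cor:harmless}
If $x\in Z_\Sigma$ and $\Sigma'$ is a pattern with $e_\sigma(x)\leq0$ for all $\sigma\in\Sigma'\setminus\Sigma$, then $x\in Z_{\Sigma'}$.
\end{cor}

\section{First-Order Theory of Labelled Forests}

\noindent Let $\Lc=\Lc_0\cup\{R_\varphi:\varphi\in\Phi\}$, so that each vector in an $\Lc$-structure has a color.

\begin{defn}
Let $V$ be an $\Lc$-structure which is a forest, and let $\theta$ be a linear map from $V$ to a model of $T$. Errors and default colors of a vector $v$ are computed at $\tp(\theta v)$. For an $I$-tuple $\bar v$, let $\xi(\bar v)=(\delta,\tp(\theta\bar v))$, where $\delta(u)$ is the color of $\sum u_iv_i$. We call $\theta$ a \emph{labelling} if the following hold.
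\begin{itemize}
\item[(L1)] The zero vector has its default color, and every literal true of a vector that lies on no fan has error at most $0$.
\item[(L2)] Suppose that a pattern $\Sigma$ is \emph{true of} a fan $p$, meaning that $I(\Sigma)\subseteq\dom p$ and $\rho(p(i))$ holds for all $(i,\rho)\in\Sigma$. Then $\xi(p\res I(\Sigma))\in Z_\Sigma$.
\end{itemize}
We call $V$ \emph{admissible} if it has a labelling.
\end{defn}

By Proposition~\ref{prop:permitted}(2), a literal true of a vector with code $i$ has error less than $2^{-i}$. So the color of every vector fits the type of its label, and $\xi(\bar v)\in X_I$ for every $I$-tuple $\bar v$. By suitability and compactness, it follows that $\tp(\theta\bar v)$ is a continuous function of the quantifier-free type of $\bar v$, independent of $V$ and $\theta$. Conversely, whether $\theta$ is a labelling depends only on the type of the tuple $(\theta v)_{v\in V}$.

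\begin{lem}\label{lem:elementary}
The admissible structures form a universal class.
\end{lem}
\begin{proof}
Leaves and labellings restrict to subspaces, so it suffices to consider an ultraproduct $V$ of labelled forests $(V_j,\theta_j)$. The fans of $V$ are the non-empty partial functions $i\mapsto[p_j(i)]$, where $p_j$ is a fan of $V_j$. Given finitely many of them, the same one is a leaf in almost all factors. The ultraproduct of the witnessing functionals, followed by a $k$-linear retraction from the ultrapower of $k$ onto $k$, shows that it is a leaf in $V$.

Let $\theta$ be the induced map into the metric ultraproduct of the models of $T$. Condition (L2) holds because $Z_\Sigma$ is closed. If $[v_j]$ lies on no fan, then for each $n$, almost no $v_j$ has a code less than $n$. So the literals true of $[v_j]$ have error at most $2^{-n}$ for every $n$, which gives (L1).
\end{proof}

\begin{lem}\label{lem:extend}
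Let $(A,\theta)$ be a labelled forest.
\begin{enumerate}
\item If $B$ is admissible and $C$ is a common closed substructure of $A$ and $B$, then $A\oplus_CB$ can be colored so as to be an admissible extension of both. Labellings of $A$ and $B$ that agree on $C$ can be extended to it.
\item Let $I$ be finite, and let $p(i)=c_iz+a_i$ for $i\in I$ be distinct vectors of $A\oplus kz$, with $a_i\in A$. Extend $\theta$ linearly to $A\oplus kz$, and suppose that $\Sigma$ is a pattern with $I(\Sigma)\subseteq I$ and $\xi(p)\in Z_\Sigma$. Add $p$ as a fan if $I\neq\varnothing$, make $\Sigma$ true of it, and decide all other literals outside $A$ by default. The result is a labelled forest in which $A$ is closed.
\end{enumerate}
\end{lem}

Note that $\xi(p)$ makes sense before the new vectors are colored, since $\sum u_ip(i)=\sum u_ia_i\in A$ for $u\in U_I$.

\begin{proof}
(1) Labellings of $A$ and $B$ restrict to tuples of the same type on $C$, so we can make them agree by amalgamating models of $T$. Extend linearly and give the vectors outside $A\cup B$ their default colors. Condition (L1) is clear, and (L2) concerns only the span of a single fan, which is contained in $A$ or in $B$.

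(2) The functional with kernel $A$ and value $1$ at $z$ shows that $A$ is closed, so we have a forest. Condition (L1) is clear, and (L2) holds for $p$ by Corollary~\ref{cor:harmless}.
\end{proof}

\begin{defn}
For uncountable $\kappa$, an admissible $N$ is \emph{$\kappa$-rich} if whenever $A\leq N$ and $A\leq B$, with $B$ admissible of size less than $\kappa$, there is a closed embedding of $B$ into $N$ over $A$.
\end{defn}

An $\aleph_1$-rich structure exists. Indeed, by Lemmas~\ref{lem:elementary} and \ref{lem:extend}(1) we can build a $\leq$-chain of length $\omega_1$ in which each structure solves all countable extension problems posed by its predecessor, and take the union. We fix an $\aleph_1$-rich $N_0$ and let
\[
T^\flat=\Th(N_0).
\]
All models of $T^\flat$ are admissible by Lemma~\ref{lem:elementary}. We need to know that the saturated ones are rich, and this is where definability of the sets $Z_\Sigma$ is used.

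Suppose that $A\leq B$ and $\dim(B/A)=1$. By Lemma~\ref{lem:tower}, $B$ has at most one fan $p$ outside $A$. If there is none, let $p$ be the empty function. We can write $B=A\oplus kz$ with $p(i)-c_iz\in A$ for all $i\in\dom p$, and we call $(z,p)$ a \emph{presentation} of $B$ over $A$.

\begin{lem}[Parallel Fans]\label{lem:parallel}
Let $B$ be admissible with presentation $(z,p)$ over $A$. Let $n<\omega$, and let $\Gamma$ be a finite set of true statements $\rho(v)$, with $\rho$ a literal and $v\in B\setminus A$. Then there are a finite $I$, a tuple $\bar a\in A^I$, and a quantifier-free formula $\chi(\bar y)$ true of $\bar a$ with the following properties.
\begin{enumerate}
\item The map $p'(i)=c_iz+a_i$ is injective, $p'\res n=p\res n$, and $\Gamma=\{\rho(p'(i)):(i,\rho)\in\Sigma\}$ for a pattern $\Sigma$.
\item If $A'$ is admissible and $A'\models\chi(\bar a')$, then there is an admissible $B'\geq A'$ with presentation $(z,\,i\mapsto c_iz+a'_i)$ such that $\Sigma$ is true of the new fan.
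\end{enumerate}
\end{lem}
\begin{proof}
Let $I_0\subseteq\dom p$ consist of the codes less than $n$ and the codes of those vectors in $\Gamma$ that lie on $p$. Let $p'$ agree with $p$ on $I_0$. Every other vector in $\Gamma$ has the form $cz+a$ with $c\neq0$ and $a\in A$. We give it its own code $i\geq n$ with $i\notin I_0$ and $c_i=c$. This defines $I$, $\bar a$, and $\Sigma$ as in (1).

Fix a labelling of $B$, and let $\Sigma_0$ be the part of $\Sigma$ with codes in $I_0$. By (L2) for $p$, we have $\xi(p')\in Z_{\Sigma_0}$. The vectors $p'(i)$ with $i\notin I_0$ lie on no fan of $B$, so (L1) and Corollary~\ref{cor:harmless} give $\xi(p')\in Z_\Sigma$. By Proposition~\ref{prop:space}, the projection of $Z_\Sigma\subseteq X_I$ to $Y_I$ is open. Hence finitely many literals true of vectors $\sum u_ia_i$, with $u\in U_I$, already guarantee membership in this projection. Let $\chi(\bar y)$ assert these literals of the vectors $\sum u_iy_i$, and also assert that the pairs $(c_i,y_i)$ are distinct.

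Suppose that $A'\models\chi(\bar a')$ and that $\theta$ labels $A'$. Then the fiber of $\xi(\bar a')$ meets $Z_\Sigma$. By Proposition~\ref{prop:space}(1), a point of the intersection has second coordinate $\tp(\theta\bar a'+t\bar c)$ for some $t$ in an elementary extension. Give $z$ the label $t$ and apply Lemma~\ref{lem:extend}(2).
\end{proof}

\begin{prop}\label{prop:rich}
For uncountable $\kappa$, every $\kappa$-saturated $N\models T^\flat$ is $\kappa$-rich.
\end{prop}
\begin{proof}
Let $A\leq N$ and $A\leq B$ with $|B|<\kappa$. For each anchor with parameters in $B$, consider the \emph{closure condition} saying that its only solutions are the finitely many that it has in $B$. An embedding of $B$ is closed exactly when it preserves all of these conditions.

First suppose that $\dim(B/A)=1$, with presentation $(z,p)$. It suffices to realize the partial type of $z$ over $A$ consisting of
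\begin{itemize}
\item[(i)] the literals true of the vectors in $B\setminus A$,
\item[(ii)] the statements $z\neq a$ for $a\in A$ and $S_{ij}(p(i),p(j))$ for $i,j\in\dom p$, and
\item[(iii)] the closure conditions.
\end{itemize}
The failures of $S_{ij}$ in $B$ are included in (iii). Fix a finite part $\pi$ of this type. Apply Lemma~\ref{lem:parallel} to the literals in $\pi$, with $n$ greater than every code mentioned in $\pi$. Extend the resulting tuple $\bar a$ so that it lists all parameters of $\pi$, and write $\pi=\pi(z,\bar a)$, expressing the vectors in (i) as $c_iz+a_i$. Let $\pi_0$ be the part of $\pi$ coming from (ii) and (iii).

For a forest $V$ and a tuple $\bar y$ in $V$ for which the pairs $(c_i,y_i)$, $i\in I$, are distinct, let $V[\bar y]$ be the forest $V\oplus kz$ with the new fan $i\mapsto c_iz+y_i$. There is an $\Lc_0$-formula $\chi_0(\bar y)$, independent of $V$, which holds in $V$ exactly when $V[\bar y]\models\pi_0(z,\bar y)$. To see this, note that the quantifiers in $\pi_0$ range over vectors with codes, and that each of these is in $V$ or is one of the finitely many vectors $c_iz+y_i$. Atomic statements about vectors $cz+v$, for specified scalars $c$, translate into statements about $V$.

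We claim that $N\models\chi_0(\bar a)$. The structures $B$ and $A[\bar a]$ have the same relations $S_{ij}$ for $i,j<n$, so $\pi_0$ holds in $A[\bar a]$. Since $N[\bar a]$ is the free amalgam of $N$ and $A[\bar a]$ over $A$, we have $A[\bar a]\leq N[\bar a]$. Hence $\pi_0$ holds in $N[\bar a]$.

Now suppose that $N_0\models\chi(\bar a')\wedge\chi_0(\bar a')$, and let $A'=\cl(\bar a')$. The universal formula $\pi_0(z,\bar a')$ holds in $N_0[\bar a']$ and so in $A'[\bar a']$. By Lemma~\ref{lem:parallel}, $A'[\bar a']$ has an admissible coloring, extending that of $A'$, in which the rest of $\pi$ holds. A closed embedding of it into $N_0$ over $A'$ gives a realization of $\pi(z,\bar a')$. Thus
\[
\forall\bar y\,\big(\chi(\bar y)\wedge\chi_0(\bar y)\to\exists z\,\pi(z,\bar y)\big)
\]
belongs to $T^\flat$, and $\pi(z,\bar a)$ is realized in $N$. Saturation finishes this case.

Lemma~\ref{lem:tower} now gives the result whenever $\dim(B/A)$ is finite. In general, we need to realize the diagram of $B$ over $A$ together with its closure conditions. A finite part of this type only mentions elements of a subspace $B_0\supseteq A$ with $\dim(B_0/A)$ finite, and any closed embedding of $B_0$ over $A$ realizes that part. We conclude by saturation again.
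\end{proof}

Fix $\kappa>2^{\aleph_0}$ and a $\kappa$-saturated, strongly $\kappa$-homogeneous $\Cf\models T^\flat$. \emph{Small} means of size less than $\kappa$, and from now on a \emph{closed set} is a small closed subspace of $\Cf$. Fix a labelling $\theta$ of $\Cf$ with values in a $\kappa$-saturated $M\models T$, and put $\Ub=\theta(\Cf)$.

\begin{cor}\label{cor:types}
Every isomorphism between closed sets is elementary, and $\acl(X)=\cl(X)$ for all small $X\subset\Cf$.
\end{cor}
\begin{proof}
By richness, these isomorphisms form a back-and-forth system. If $v\notin C=\cl(X)$, then a closed embedding of the free amalgam of $n$ copies of $\cl(Cv)$ over $C$ gives $n$ conjugates of $v$ over $C$.
\end{proof}

\begin{prop}\label{prop:labels}
$\Ub$ is a $\kappa$-saturated elementary submodel of $M$. Furthermore, suppose that $A$ is a closed set, $B\geq A$ is small, and $\theta':B\to\Ub$ is a labelling extending $\theta\res A$. Then there is a closed embedding $h:B\to\Cf$ over $A$ with $\theta h=\theta'$. Given a closed set $D\supseteq A$, we may also require that $h(B)\cap D=A$.
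\end{prop}
\begin{proof}
Let $A$ be a closed set and $t\in M$. By Lemma~\ref{lem:extend}(2) with $I=\varnothing$ and richness, there is a $z\in\Cf$ with $\theta z\equiv_{\theta A}t$. So $\Ub$ realizes every $1$-type over each of its small subsets. It is therefore metrically closed, elementary by the Tarski--Vaught test, and $\kappa$-saturated.

For the rest, enlarge $D$ so that $\theta'(B)\subseteq\theta(D)$. Label $B\oplus_AD$ using $\theta'$ and $\theta$, and let $h$ be a closed embedding of it over $D$. For $b\in B$, choose $v\in D$ with $\theta'b=\theta v$. The color of $b-v$ fits $\tp(0)$, so $\theta(hb-v)=0$.
\end{proof}

\begin{defn}
An element $z$ is \emph{plain} over a closed set $B$ if $z\notin B$, the space $B\oplus kz$ is closed and has no fan outside $B$, and all of its vectors outside $B$ have their default colors.
\end{defn}

\begin{cor}\label{cor:plain}
For each closed set $B$ and $t\in\Ub$, there are plain elements over $B$ with label $t$, and they all have the same type over $B$. If $z$ is plain over $B$ and $v\in B$, then $z+v$ is plain over every closed $D\subseteq B$.
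\end{cor}
\begin{proof}
The first assertion follows from Lemma~\ref{lem:extend}(2), Proposition~\ref{prop:labels}, and Corollary~\ref{cor:types}. For the second, $B\oplus kz$ is the free amalgam of $B$ and $D\oplus k(z+v)$ over $D$, so $D\oplus k(z+v)$ is closed.
\end{proof}

\section{Simplicity of $T^\flat$}

\noindent In the following, a map defined on a set is identified with the tuple of its values.

\begin{lem}\label{lem:glue}
Let $A$ and $B$ be free closed sets and let $C=A\cap B$. Let $(h_s)$ be a small non-empty family of closed embeddings $B\to\Cf$ over $C$ such that $h_s(b)=h_{s'}(b')$ always implies $b=b'$. Suppose that $\theta':A\to\Ub$ satisfies
\[
(\theta',\theta h_s)\equiv(\theta\res A,\theta\res B)
\]
in $T$ for every $s$. Then there is an $h:A\to\Cf$ with $(hA,h_sB)\equiv(A,B)$ in $T^\flat$ for every $s$.
\end{lem}
\begin{proof}
The hypothesis implies that $\theta'$ is a labelling of $A$ that agrees with $\theta$ on $C$. Let $D=\cl(\bigcup_sh_sB)$. Form the abstract free amalgam $E=A\oplus_CD$, and extend $\theta'$ and $\theta\res D$ linearly to $E$. Since $A$ and $B$ are free, the map $g_s(a+b)=a+h_sb$ is an $\Lc_0$-isomorphism from $A+B\subset\Cf$ onto $A+h_sB\subseteq E$. It preserves the types of tuples of labels.

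If $g_s(a+b)=g_{s'}(a'+b')$, then $a-a'\in C$ and $h_s(b+a-a')=h_{s'}(b')$, so $a+b=a'+b'$. We can therefore transport colors along all of the $g_s$ at once. This is compatible with the colors of $D$, because $(A+h_sB)\cap D=h_sB$. Give the remaining vectors their default colors. Each fan of $E$ is contained in $A$ or in $D$, so (L2) holds. A vector on no fan either has its default color or has the color and label type of a vector of $\Cf$ on no fan, so (L1) holds.

Let $h$ be a closed embedding of $E$ into $\Cf$ over $D$. Since $E$ is the free amalgam of $A+h_sB$ and $D$ over $h_sB$, the image of $hg_s$ is closed. So $hg_s$ is elementary by Corollary~\ref{cor:types}.
\end{proof}

\begin{prop}\label{prop:simple}
$T^\flat$ is simple.
\end{prop}
\begin{proof}
It is enough to show that for each finite tuple $\bar a$ and small model $B$, the type $\tp(\bar a/B)$ does not divide over some countable subset of $B$ \cite[Sec.~7.2]{TZ}. Note that $B$ is closed.

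Let $A_0=\bar a^B$. Given a countable $A_n$, use simplicity of $T$ to find a countable $C_n\subseteq B$ such that no type over $\theta B$ of a finite tuple from $\theta A_n$ divides over $\theta C_n$. Let $A_{n+1}=\cl(A_n\cup C_n)$. Put $A=\bigcup_nA_n$ and $C=A\cap B$. By Lemma~\ref{lem:countable}, $A$ is countable, and $A$ and $B$ are free.

Let $(h_sB)_{s<\omega}$ be a $C$-indiscernible sequence with $h_0$ the identity. If $h_s(b)=h_{s'}(b')$ for some $s<s'$, then $h_0(b)=h_2(b')=h_1(b)$ and $h_0(b)=h_1(b')$ by indiscernibility, so $b=b'$. The sequence $(\theta h_s)_{s<\omega}$ is indiscernible in $T$ over $\theta C$, and hence over each $\theta C_n$. By the choice of the $C_n$ and saturation of $\Ub$, there is a $\theta'$ as in Lemma~\ref{lem:glue}. That lemma gives a tuple $h\bar a$ with $(h\bar a,h_sB)\equiv(\bar a,B)$ for all $s$. Hence $\tp(\bar a/B)$ does not divide over $C$.
\end{proof}

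\section{Imaginaries in $T^\flat$}

\noindent To compute thorn-forking we need to understand imaginaries. We say that $\Ub$ has \emph{connected types} if for every small tuple $\bar b$ and small set $X$ in $\Ub$, the set of realizations of $\tp(\bar b/X)$ in $\Ub$ is connected in the product of the metric topologies.

\begin{lem}\label{lem:intersect}
(Connected types.) If $A$ and $B$ are free closed sets and $C=A\cap B$, then $\dcl^\eq(A)\cap\dcl^\eq(B)=\dcl^\eq(C)$.
\end{lem}
\begin{proof}
Let $e=g(\bar a)=f(\bar b)$, where $\bar a\in A$, $\bar b\in B$, and $f$ and $g$ are $\varnothing$-definable. Let $H$ be the set of closed embeddings $B\to\Cf$ over $C$. By Corollary~\ref{cor:types}, these are exactly the realizations of $\tp(B/C)$.

\emph{Claim.} If $h_0,h_1\in H$ and $\theta h_0=\theta h_1$, then $f(h_0\bar b)=f(h_1\bar b)$.

\emph{Proof of claim.} By Proposition~\ref{prop:labels} there is a third element of $H$ with the same labels whose image meets both $h_0B$ and $h_1B$ in $C$. So we may assume that $h_0B\cap h_1B=C$. After applying an automorphism over $C$, we may also assume that $h_0$ is the identity. Lemma~\ref{lem:glue} with $\theta'=\theta\res A$ gives an $h$ such that $f(h_0\bar b)=g(h\bar a)=f(h_1\bar b)$. \hfill$\square_{\text{claim}}$

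By Proposition~\ref{prop:labels}, the set $\Omega=\{\theta h:h\in H\}$ consists of all realizations of $\tp(\theta\res B/\theta C)$. By the claim, $\theta h\mapsto f(h\bar b)$ is a well-defined function on $\Omega$. By compactness, the conclusion of the claim already holds whenever $\theta h_0$ and $\theta h_1$ are within a fixed $\e>0$ on a fixed finite subset of $B$. So this function is locally constant, and hence constant. Therefore every automorphism over $C$ fixes $e$.
\end{proof}

\begin{prop}\label{prop:wei}
(Connected types.) For every imaginary $e$ there is a closed set $C\subseteq\acl^\eq(e)$ with $e\in\dcl^\eq(C)$.
\end{prop}
\begin{proof}
Write $e=f(\bar a)$ with $f$ $\varnothing$-definable. By simplicity there is a Morley sequence $(\bar a_r)_{r\in\Rb\cup\{\infty\}}$ over $e$ with $\bar a_\infty=\bar a$. For $J\subseteq\Rb$, let $B_J=\cl(\{\bar a_r:r\in J\})$. Put $B=B_\Rb$, $A=\bar a^B$, and $C=A\cap B$. By Lemmas~\ref{lem:countable} and \ref{lem:intersect}, $C$ is countable and $e\in\dcl^\eq(C)$.

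Choose a countable $J$ with $C\subseteq B_J$, and a real number $s$ with $J\cap(J+s)=\varnothing$. By indiscernibility, some automorphism fixes $\bar a$ and sends $\bar a_r$ to $\bar a_{r+s}$ for all $r\in\Rb$. It fixes $B$, $A$, and $C$ setwise, so $C\subseteq B_J\cap B_{J+s}$. Disjoint parts of a Morley sequence over $e$ are independent over $e$, and so $C\subseteq\acl^\eq(e)$.
\end{proof}

\section{Main Theorems}

\noindent Let $G$ be the additive group of $\Cf$ and let $K=\ker\theta$. Since $\|\theta v\|$ is a continuous function of $\tp(v)$, the group $K$ is type-definable over $\varnothing$, and $\theta$ identifies $G/K$ with $\Ub$. In the next lemma, definability allows parameters and imaginary sorts.

\begin{lem}\label{lem:no-envelope}
If $\Ub$ is connected and non-trivial, then no proper definable subgroup of $G$ contains $K$. Moreover, $K$ is not definably isomorphic to an intersection of a small family of definable subgroups of any definable group.
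\end{lem}
\begin{proof}
By compactness, a definable subgroup $H\supseteq K$ contains $\{v:\|\theta v\|<\e\}$ for some $\e>0$. So $\theta H$ is an open subgroup of $\Ub$. It is therefore all of $\Ub$, and $H=G$.

Suppose that $f:\bigcap_jH_j\to K$ is a relatively definable isomorphism, where the family of definable subgroups $H_j$ is closed under finite intersections. By compactness, $f$ extends to a definable injective homomorphism from some $H_{j_0}$ to $G$. By the first part, $f(H_j)=G$ whenever $H_j\subseteq H_{j_0}$. Hence $\bigcap_jH_j=H_{j_0}$ and $K=G$, which is false.
\end{proof}

Let $\Sol$ be the Pontryagin dual of the discrete group $\Qb$. This is a non-trivial compact connected metrizable group, and it is a $\Qb$-vector space in which each scalar acts continuously.

\begin{thm}\label{thm:groups}
There is a simple theory in a countable language, expanding a $\Qb$-vector space $G$, such that $G^0_X=G$ and $G/G^{00}_X\cong\Sol$ for every small set $X$. The type-definable group $G^{00}_X$ is not an intersection of definable groups.
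\end{thm}
\begin{proof}
Let $k=\Qb$. Let $T$ be the theory of the vector space $\Sol$ with an invariant metric bounded by $1$ and with predicates for a countable family of continuous functions that separates points. Since $\Sol$ is compact, it is the only model of $T$, and each element is determined by its type. So every $S_1(\bar a)$ is $\Sol$ itself, in which all closed sets are definable. Nothing divides, since indiscernible sequences are constant. Thus $T$ is suitable, $T^\flat$ is simple by Proposition~\ref{prop:simple}, and $\Ub=\Sol$.

The group $G$ is divisible, so $G^0_X=G$. The index of $K$ is bounded, so $G^{00}_X\subseteq K$. Conversely, let $v\in K$, let $N\supseteq X$ be a small model, and let $z$ be plain over $\cl(Nv)$. By Corollary~\ref{cor:plain}, $z\equiv_Nz+v$. So these two elements lie in the same coset of $G^{00}_X$, and $v\in G^{00}_X$. Hence $G^{00}_X=K$, and Lemma~\ref{lem:no-envelope} applies.
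\end{proof}

\begin{thm}\label{thm:thorn}
There is a simple theory in a countable language, expanding an $\Fb_2$-vector space $G$, in which
\begin{enumerate}
\item some type-definable subgroup of unbounded index is contained in no proper definable subgroup of $G$, and
\item there are elements $z$ and $b$ such that $\tp(z/b)$ divides over $\varnothing$, but $z$ is thorn-independent from $b$ over $\varnothing$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $T$ be the theory of atomless probability algebras, which is complete and stable and has quantifier elimination \cite[Sec.~16]{BBHU}. Symmetric difference makes its models $\Fb_2$-vector spaces, with $\|t\|=\mu(t)$. The Fourier coefficients of the joint distribution of events $t_1,\dots,t_n$ are the numbers $1-2\mu(\sum u_it_i)$ for $u\in\Fb_2^n$, so these determine $\tp(\bar t)$. A $1$-type over a finite tuple is given by the measures of the intersections of $x$ with finitely many atoms, and the metric on types is the $\ell^1$-distance between these lists. This metric induces the logic topology, so all closed sets of such types are definable. Therefore $T$ is suitable and $T^\flat$ is simple.

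Let $\bar t$ and $\bar t'$ be small tuples in $\Ub$ of the same length and let $X\subset\Ub$ be small. By saturation there is an increasing family of events $(s_r)_{r\in[0,1]}$ with $\mu(s_r)=r$ which is stochastically independent of $\bar t\,\bar t'X$. Then $r\mapsto(\bar t'\cap s_r)\cup(\bar t\setminus s_r)$ is a continuous path from $\bar t$ to $\bar t'$. If $\bar t\equiv_X\bar t'$, then the joint distribution with $X$ is constant along this path. So $\Ub$ is connected and has connected types. As $\Ub$ is saturated and not compact, it is not small, and (1) follows from Lemma~\ref{lem:no-envelope}.

For (2), let $(t_n)_{n<\omega}$ be independent events of measure $\frac12$, and let $b_n$ be plain over $0$ with label $t_n$. Default colors depend only on the type of the label, so all of the $b_n$ have the same type by Corollary~\ref{cor:types}. Let $b=b_0$, and let $z$ be plain over $\cl(b)$ with label $t_0$. By continuity, some formula $\psi(x,y)\in\tp(z,b)$ implies $d(\theta x,\theta y)<\frac14$. The $t_n$ have pairwise distance $\frac12$, so the formulas $\psi(x,b_n)$ are pairwise inconsistent. Hence $\tp(z/b)$ divides over $\varnothing$.

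It remains to verify Definition~\ref{defn:thorn}. Given a small set of imaginaries $B'\ni b$, choose a closed set $B\ni b$ with $B'\subseteq\dcl^\eq(B)$. Let $z'$ be plain over $B$ with label $t_0$. Then $z'\equiv_bz$ by Corollary~\ref{cor:plain}. Suppose that $D\subseteq\acl^\eq(B')$, and let $D_0=\acl^\eq(D)\cap\Cf$. This is a closed subset of $B$, and $\acl^\eq(D_0)=\acl^\eq(D)$ by Proposition~\ref{prop:wei}. By Corollaries~\ref{cor:types} and \ref{cor:plain}, the real elements of $\acl^\eq(z'D)$ are exactly those of $D_0\oplus\Fb_2z'$.

Now let $e\in\acl^\eq(z'D)\cap\acl^\eq(B')$, and let $C$ be as in Proposition~\ref{prop:wei}. Then
\[
C\subseteq(D_0\oplus\Fb_2z')\cap B=D_0,
\]
and so $e\in\acl^\eq(D)$.
\end{proof}

Hrushovski's theorem for stable theories has two parts: a type-definable group embeds in a definable group, and inside that group it is an intersection of definable subgroups. We have shown that the second part fails in simple theories, however the embedding is chosen. Our examples say nothing about the first part.

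\begin{quest}
Is every type-definable group in a simple theory a subgroup of a definable group?
\end{quest}

We have also used commutativity throughout, since leaves are defined by linear functionals. It is not clear what should replace them in a non-abelian group.

\begin{quest}
Which compact groups have the form $G/G^{00}_X$ for a group $G$ definable in a simple theory? In particular, can $G^0_X/G^{00}_X$ be non-abelian?
\end{quest}

\end{document}
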